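# The three dimensional Grad–Rubin problem in the large

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three dimensional magneto-hydrostatic equations with Grad–Rubin boundary conditions and no smallness assumption. In any bounded Lipschitz domain, a nowhere vanishing magnetic field and a pressure given on the boundary are the traces of a weak equilibrium of class $C^\beta$, $\beta<1/3$, if and only if their total flux, force and torque vanish. In particular, the Grad–Rubin problem is solvable for arbitrarily large data, even when tangency points and interior nulls are present. The exponent $1/3$ is sharp, and it is also the threshold for local uniqueness near the uniform field. Finally, in a bent duct we find smooth data that have uniformly bounded weak solutions but no classical solution of comparable size, because the current would blow up at a finite distance from the inlet.

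## 1. Introduction and prior results

A static plasma with magnetic field $B$ and pressure $p$ satisfies the magneto-hydrostatic (MHS) equations
$$j\times B=\nabla p,\qquad j=\nabla\times B,\qquad \operatorname{div}B=0\quad\text{in }\Omega. \tag{1.1}$$
In terms of the total pressure $P=p+\frac12|B|^2$ they become the steady Euler equations
$$\operatorname{div}(B\otimes B-PI)=0,\qquad \operatorname{div}B=0. \tag{1.2}$$
A *weak solution* is a pair $(B,p)\in C^0(\overline\Omega)$ that satisfies (1.2) in the sense of distributions.

Let $n$ be the outer normal and $\partial\Omega_\pm=\{\pm B\cdot n>0\}$. Grad and Rubin [16] proposed several boundary value problems for (1.1). The one that concerns us prescribes
$$B\cdot n\ \text{ on }\partial\Omega,\qquad B_\tau=B-(B\cdot n)n\ \text{ on }\partial\Omega_-. \tag{1.3}$$
In the others, $B_\tau$ is replaced by $p$ on $\partial\Omega_-$, together with either $p$ on $\partial\Omega_+$ or $j\cdot n$ on one of $\partial\Omega_\pm$.

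The classical theory in three dimensions is perturbative. Alber [1] treated the problem with $p$ and $j\cdot n$ given on $\partial\Omega_-$, and Seth [22] extended his result to domains with edges. Problem (1.3) was solved near the uniform field by Alonso-Orán and Velázquez [3] in two dimensions, and by Alonso-Orán, Sánchez-Simón del Pino and Velázquez [2] in the slab $\mathbb T^2\times(0,L)$. Perturbations of a dipole in an exterior domain are studied in [21]. The paper [2] asks what happens for general fields and geometries, and in particular when $B\cdot n$ vanishes somewhere on the boundary.

Weak steady Euler flows were constructed in $L^\infty$ by Choffrut and Székelyhidi [7], and in $C^\alpha$ for some small $\alpha>0$ by Enciso, Peñafiel-Tomás and Peralta-Salas [12]. These works do not address (1.3). For the time dependent equations, the Onsager exponent $1/3$ was reached by Isett [18] and, in two dimensions, by Giri and Radu [15]. An extension theorem for such flows is proved in [13].

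In this article we study (1.3) for data of arbitrary size in arbitrary geometry.

### 1.1. Notation

The ambient space $\mathbb M$ is $\mathbb R^3$ or $\mathbb T^2\times\mathbb R$. Its Killing fields are the fields $a+a'\times x$ in the first case and the constants in the second. The *slab* is $\mathbb T^2\times(0,L)$, and the subscript $h$ denotes horizontal components.

We write $(\operatorname{div}E)_i=\partial_jE_{ij}$ and $u^{\otimes2}=u\otimes u$. A function $g$ is *Gevrey* if $|\nabla^kg|\le C^{k+1}k!^2$ for all $k$. All cut-off functions are rescalings of fixed Gevrey functions. We fix a radial Gevrey function $\rho\ge0$ of integral one, supported in the unit ball. For a kernel $k$ we put $k_s=s^{-3}k(\cdot/s)$.

### 1.2. The main results: novelties and strategy

**Theorem 1.1.** *Let $0<\beta<1/3$ and let $\Omega\subset\mathbb R^3$ be a bounded connected Lipschitz domain. Let $B_*:\partial\Omega\to\mathbb R^3\setminus\{0\}$ and $p_*:\partial\Omega\to\mathbb R$ be Lipschitz, and put $P_*=p_*+\frac12|B_*|^2$. There is a weak solution $(B,p)\in C^\beta(\overline\Omega)$ with $(B,p)=(B_*,p_*)$ on $\partial\Omega$ if and only if*
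$$\int_{\partial\Omega}B_*\cdot n=0,\qquad \int_{\partial\Omega}\big[(B_*\cdot n)B_*-P_*n\big]\cdot K=0\quad\text{for every Killing field }K. \tag{1.4}$$
*The field $B$ can be chosen with finitely many zeros. The same equivalence holds in the slab if $B_{*3}>0$, and then $B$ can be chosen with $B_3>0$ everywhere.*

For force-free fields, (1.4) is the force and torque test used in the reconstruction of coronal fields [4].

**Corollary 1.2.** *Let $\Omega$, $\beta$ and $B_*$ be as in Theorem 1.1. Assume that $\int_{\partial\Omega} B_*\cdot n=0$ and that $B_*\cdot n>0$ on some smooth open piece of $\partial\Omega$. Then problem (1.3), with the data given by $B_*$, has a weak solution in $C^\beta(\overline\Omega)$.*

In the slab, the other Grad–Rubin problems are solvable for large data as well; see Remark 5.2. The next result shows that the exponent cannot be raised.

**Theorem 1.3.**

*(i) If $\beta>1/3$, every weak solution in $C^\beta$ satisfies $\operatorname{div}(pB)=0$, and Theorem 1.1 is false.*

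*(ii) There is $\varepsilon_0=\varepsilon_0(L)>0$ with the following property. Let $(\bar B,\bar p)$ be a $C^1$ solution in the closed slab with $\|\bar B-e_3\|_{C^1}\le\varepsilon_0$. Let $(B,p)\in C^\beta$, $\beta>1/3$, be a weak solution with the same data (1.3) and $\|B-e_3\|_{\infty}\le\varepsilon_0$. Then $B=\bar B$.*

*(iii) If $\beta<1/3$, every solution in $C^1(\overline\Omega)$ with $\bar B\not\equiv0$ is a limit in $C^\beta$ of weak solutions with $B\ne\bar B$ that agree with it near $\partial\Omega$.*

Thus, for small data, the solution of [2] is locally unique in $C^\beta$ for $\beta>1/3$ and is not for $\beta<1/3$.

Our last result shows that classical solutions cannot be expected in Corollary 1.2 with the same control. Take a smooth embedded plane curve $\mathsf c(s)$, $0\le s\le L$, parametrized by arc length. Let $(\mathsf t,\mathsf n,\mathsf b)$ be its positively oriented frame, with $\mathsf t'=\mathsf k\,\mathsf n$ and $\mathsf b$ constant. Assume that $\mathsf k\ge0$, that $\mathsf k\not\equiv0$, and that $\mathsf k$ vanishes near both ends.

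Let $\Sigma\subset\mathbb R^2$ be a small triangle with a vertex at $0$, whose sides there have the directions $\tau_\pm=(\cos\frac\vartheta2,\pm\sin\frac\vartheta2)$, with $0<\vartheta<\pi/2$. The *duct* is
$$\Omega=\{\mathsf c(s)+y_1\mathsf n+y_2\mathsf b:\ 0<s<L,\ y\in\Sigma\}.$$

**Theorem 1.4.** *Let $0<\beta<1/3$. There are $M_0,c_0>0$, depending only on $\beta$ and the duct, with the following property. Let $\sigma>0$, and let $V_0\in C^\infty(\overline\Sigma)$ satisfy $\frac12\le V_0\le2$, $V_0(0)=1$ and $\nabla V_0(0)=(0,-\sigma)$. Consider (1.3) with the data given by $B_*=V_0(y)\mathsf t$.*

*(i) There is a weak solution in $C^\beta(\overline\Omega)$ with $B\cdot\mathsf t>0$ and $|B|\le M_0$.*

*(ii) Every solution that is $C^2$ up to the boundary near the edge $\{y=0\}$ satisfies $\sup|B|\ge c_0\sigma^{2/3}$.*

The field $V_0\mathsf t$ is an exact solution near both ends of the duct, so (ii) is not caused by incompatible data at the ends.

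These results have limits. The solutions of Theorem 1.1 need not satisfy $\operatorname{div}(pB)=0$, and for general data they cannot. Theorem 1.4 uses the edge and does not exclude classical solutions of very large amplitude. We do not decide whether large data in the slab admit classical solutions.

**Strategy.** Theorem 1.1 is proved by convex integration [20, 9]. As in [12], we use waves whose wave vector is orthogonal to the field. Waves with different directions interact strongly, so they must have disjoint supports. Following the idea of the Newton step of Giri and Radu [15], we arrange this by a correction that solves the linearized equations. Three features make the scheme work for boundary value problems.

- The correction is built in small flow boxes, by integrating along field lines. It needs no global time variable and it preserves compact supports.
- We propagate bounds on all derivatives along and across the field, so the rough iterates are never mollified. Estimates of this type appear in [19, 5].
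- Large stresses are first removed by waves with a strongly skewed profile, which do not create zeros of the field.

Theorem 1.3 uses the commutator estimate of [8, 10] and a relative energy (compare [6]). The new point there is the control of the pressure work. Theorem 1.4 combines Hawthorne's formula for secondary vorticity [17] with the corner mechanism that Elgindi and Jeong [11] found for the Boussinesq system.

### 1.3. Plan of the paper

Section 2 sets up the function classes and operators. Section 3 treats the linearized equations, and Section 4 gives one step of the iteration. Section 5 proves Theorem 1.1, Corollary 1.2 and Theorem 1.3(iii). Section 6 completes the proof of Theorem 1.3, and Section 7 proves Theorem 1.4.

## 2. Preliminaries: functional setting and auxiliary results

### 2.1. Classes of functions

Let $\lambda$ be a large parameter. The symbol $\ell$ stands for $(\log\lambda)^C$, where $C$ may change from line to line and depends only on quantities fixed before $\lambda$. We write $X\lesssim Y$ for $X\le\ell Y$. All frequencies used together with $\lambda$ are bounded by a fixed power of it.

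Given a finite family $\mathcal Z$ of vector fields on an open set, we write $f\in\mathcal O_{\mathcal Z}(A)$ if
$$|Z_1\cdots Z_kf|\le A\,\ell^{k+1}k!^2\qquad\text{for all }k\ge0,\ Z_i\in\mathcal Z. \tag{2.1}$$
If this holds with $\ell=1$, we write $f\in\mathcal O^*_{\mathcal Z}(A)$.

**Lemma 2.1.** *Let $\mathcal O=\mathcal O_{\mathcal Z}$.*

*(a) We have $\mathcal O(A)\cdot\mathcal O(A')\subset\mathcal O(AA')$, and $Z\mathcal O(A)\subset\mathcal O(A)$ for $Z\in\mathcal Z$.*

*(b) If $Zf\in\mathcal O(1)$ for all $Z\in\mathcal Z$, and $|\nabla^kg|\le A\ell^{k+1}k!^2$ on the range of $f$, then $g\circ f\in\mathcal O(A)$.*

*(c) Let $Y_i=\sum_{Z}c_{iZ}Z+c_i$, with scalar or matrix coefficients uniformly in $\mathcal O(1)$. If $f\in\mathcal O(A)$, then $|Y_1\cdots Y_kf|\le A\ell^{k+1}k!^2$.*

*(d) If $|f|\lesssim A$ and $Zf=c_Zf$ for all $Z\in\mathcal Z$, with matrices $c_Z\in\mathcal O(1)$, then $f\in\mathcal O(A)$.*

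*Proof.* Part (a) follows from the Leibniz rule and $(k+1)!^2\le4^kk!^2$.

For (b), Faà di Bruno's formula is a sum over the partitions of $\{1,\dots,k\}$ into blocks $I_1,\dots,I_m$. Each term is at most $A\ell^{2k+1}(m!\prod|I_i|!)^2$. We have $m!\prod|I_i|!\le k!$, and the sum of these numbers over all partitions is $2^{k-1}k!$.

For (c), expand by the Leibniz rule. Each term is a product of $k+1$ factors carrying $j_0,\dots,j_k$ derivatives, with $\sum j_i\le k$. It is therefore at most $A\ell^{2k+1}k!\prod j_i!$. The sum of $\prod j_i!$ over all terms is at most
$$C^k\Big[\tfrac1{1-t}\big(\tfrac d{dt}+1\big)\Big]^k\tfrac1{1-t}\Big|_{t=0}\le(2C)^kk!.$$

For (d), write $Z_1\cdots Z_kf=\mathsf Cf$. Then $\mathsf C^T=(Z_1+c_{Z_1}^T)\cdots(Z_k+c_{Z_k}^T)I$, and (c) applies. ∎

For a vector field $u$ and $1\le\mu\le\lambda$, put $D=u\cdot\nabla$. We denote by $\mathcal O_{u,\lambda,\mu}$ the class associated with $\{\lambda^{-1}\partial_1,\lambda^{-1}\partial_2,\lambda^{-1}\partial_3,\mu^{-1}D\}$. It grows with $\lambda$ and $\mu$. The isotropic class associated with $\{s\partial_1,s\partial_2,s\partial_3\}$ is denoted by $\mathcal G_s$.

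For $\mathcal O=\mathcal O_{u,\lambda,\mu}$, Lemma 2.1 gives the following rules.

- **(R1)** If $|u|\lesssim1$ and $\nabla u\in\mathcal O(\mu)$, then $u\in\mathcal O(1)$. This is (d) for $f=(u,1)$.
- **(R2)** If $u\in\mathcal O(1)$ or $u\in\mathcal G_{1/\mu}(1)$, then $\mathcal G_{1/\mu}(A)\subset\mathcal O(A)$. This follows from (b) for $f=\mu x$, or from (c), respectively.
- **(R3)** If $w\in\mathcal O(\mu/\lambda)$, then $\mathcal O_{u+w,\lambda,\mu}=\mathcal O$. This is (c), applied in both directions.
- **(R4)** If $\nabla u\in\mathcal O(\mu)$ and $\nabla f\in\mathcal O(A)$, then $|\nabla Z_1\cdots Z_kf|\le A\ell^{k+1}k!^2$. This follows from (c) and $\nabla Zf=(Z+(\nabla Z)^T)\nabla f$.

### 2.2. Truncated singular integrals

In this subsection and in Subsection 3.1 we assume that
$$1\le\nu\le\mu\le\lambda,\qquad\mathcal O=\mathcal O_{u,\lambda,\mu},\qquad |u|\lesssim1,\qquad\nabla u\in\mathcal O(\nu)\ \text{ on }\mathbb M. \tag{2.2}$$
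The functions on which we operate have compact support in a region where $\operatorname{div}u=0$.

By Newton's theorem, the decaying solution of $\Delta k^0=\rho_{1/2}-\rho$ is supported in the closed unit ball. It is also Gevrey. With $s_i=2^{-i}/\nu$, define
$$Jf=\rho_{1/\nu}*f,\qquad\mathcal Nf=\sum_{i\ge0}s_i^2\,k^0_{s_i}*f.$$
Then $\Delta\mathcal N=I-J$, and both operators enlarge supports by at most $1/\nu$.

**Lemma 2.2.** *If $f\in\mathcal O(A)$, then $Jf$ and $\nabla^2\mathcal Nf$ belong to $\mathcal O(A)$, while $\nabla Jf$ and $[D,\nabla^2\mathcal N]f$ belong to $\mathcal O(\nu A)$.*

*Proof.* Let $k$ be Gevrey and supported in the closed unit ball, and let $0<s\le1$. Put $\hat Z=Z_x+Z_y$. The fields $Z$ are divergence free on the support of $f$, so
$$Z_1\cdots Z_m(k_s*f)(x)=\int\hat Z_1\cdots\hat Z_m\big[k_s(x-y)f(y)\big]\,dy.$$
Suppose that $\nabla F\in\mathcal O(A')$. By (R4) and the mean value theorem, $(F(x)-F(y))/s$ belongs to $\mathcal O_{\hat{\mathcal Z}}(A')$ on $\{|x-y|<2s\}$.

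Taking $F(x)=x$ and using Lemma 2.1(b), we get $k((x-y)/s)\in\mathcal O_{\hat{\mathcal Z}}(1)$. Hence $k_s*f\in\mathcal O(A)$, uniformly in $s$.

The commutator $[D,k_s*]$ has the kernel $(\nabla k)_s(x-y)\cdot(u(x)-u(y))/s$. Taking $F=u$ gives $[D,k_s*]f\in\mathcal O(\nu A)$.

This proves the claims on $J$. It also handles the $O(\log\lambda)$ terms of $\nabla^2\mathcal N=\sum(\nabla^2k^0)_{s_i}*$ with $s_i\ge1/\lambda$. For the remaining terms we use
$$(\partial_jk)_s*f=s\,k_s*\partial_jf,\qquad[D,\partial_j]=-\partial_ju\cdot\nabla.$$
These identities give an extra factor $s_i\lambda$, which is summable. ∎

For a matrix field $H$, put $V=\operatorname{div}H$ and
$$(\mathcal PH)_{ij}=\mathcal N(\partial_jV_i-\partial_iV_j),\qquad\mathcal QH=\mathcal N\operatorname{div}V,$$
$$(\mathcal RH)_{ij}=\mathcal N(\partial_jV_i+\partial_iV_j-\delta_{ij}\operatorname{div}V).$$
These operators are linear combinations of the entries of $\nabla^2\mathcal N$, and
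$$\operatorname{div}H=\operatorname{div}(JH+\mathcal PH)+\nabla\mathcal QH,\qquad\operatorname{div}H=\operatorname{div}(JH+\mathcal RH). \tag{2.3}$$
The second identity gives the following statement.

**Lemma 2.3.** *Let $E$ be symmetric. Suppose that $\operatorname{div}E=\operatorname{div}E'$ and that $E',JE\in\mathcal O(A)$. Then $S=JE+\mathcal RE'$ is symmetric, belongs to $\mathcal O(A)$, and satisfies $\operatorname{div}S=\operatorname{div}E$.*

### 2.3. Decomposition of symmetric matrices

Let $\xi_1,\dots,\xi_6$ be the vectors $e_a\pm e_b$ with $a<b$. The matrices $\xi_j^{\otimes2}$ form a basis of the symmetric matrices, and their sum is $4I$. Hence there are positive analytic functions $\Gamma_j$ such that
$$S=\sum_{j=1}^6\Gamma_j(\mathsf W,S)^2\,\mathsf W_j \tag{2.4}$$
for all symmetric $S$ near $I$ and all symmetric $\mathsf W_j$ near $\xi_j^{\otimes2}$.

### 2.4. The divergence equation

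We use Bogovskii's theorem [14, Section III.3]. Let $U$ be a bounded connected Lipschitz domain, $1<r<\infty$ and $m\in\{0,1\}$. Then every $f\in W^{m,r}_0(U)$ of mean zero is the divergence of a field in $W_0^{m+1,r}(U)$, whose norm is controlled by that of $f$. The proof, by a partition of unity, applies to the slab as well.

**Lemma 2.4.** *Let $U$ be such a domain or the slab, and let $F\in L^r(U)$ be orthogonal to the Killing fields. Then $F=\operatorname{div}R$ for a symmetric $R\in W_0^{1,r}(U)$ with $\|R\|_{W^{1,r}}\le C\|F\|_{L^r}$.*

*Proof.* Solve $\operatorname{div}H=F$ row by row, and let $\mathsf A$ be the antisymmetric part of $H$. In $\mathbb R^3$, orthogonality to the rotations gives $\int\mathsf A=0$. In the slab we achieve this by adding to $H$ divergence free tensors $\chi(x_3)\,c\otimes e_a$, with $a=1,2$ and $\chi\in C_c^\infty(0,L)$.

Next solve $\partial_k\Xi_{ijk}=\mathsf A_{ij}$, with $\Xi\in W_0^{2,r}$ antisymmetric in $i,j$. Belinfante's formula
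$$R_{ij}=H_{ij}-\partial_k(\Xi_{ijk}-\Xi_{ikj}-\Xi_{jki})$$
defines a symmetric tensor. The bracket is antisymmetric in $j,k$, so $\operatorname{div}R=F$. ∎

## 3. The linearized problem

### 3.1. Reduction to transport

**Lemma 3.1.** *Assume (2.2). Let $\Psi\in\mathcal O(A)$ be antisymmetric, and put $w=\operatorname{div}\Psi$ and $E=u\otimes w+w\otimes u$. Then $\operatorname{div}w=0$, $JE\in\mathcal O(\nu A)$, and $\operatorname{div}E=\operatorname{div}(D\Psi+E'')$ with $E''\in\mathcal O(\nu A)$.*

*Proof.* We have $u_iw_j=\partial_k(u_i\Psi_{jk})-\Psi_{jk}\partial_ku_i$. By Lemma 2.2, this gives the bound on $JE$. The first term on the right is annihilated by $\partial_j$. Moreover,
$$\partial_j(w_iu_j)=\partial_j(D\Psi_{ij}-\Psi_{ik}\partial_ku_j).$$
So we may take $E''_{ij}=-\Psi_{jk}\partial_ku_i-\Psi_{ik}\partial_ku_j$. ∎

**Lemma 3.2.** *Assume (2.2), and let $G\in\mathcal O(A)$ be symmetric. Put $\Psi=\mathcal PG\in\mathcal O(A)$, $w=\operatorname{div}\Psi$ and $\pi=\mathcal QDG\in\mathcal O(\mu A)$. Then there is a symmetric $S\in\mathcal O(\nu A)$ such that*
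$$\operatorname{div}(u\otimes w+w\otimes u+\pi I)=\operatorname{div}(DG+S).$$

*Proof.* Let $\mathcal E=u\otimes w+w\otimes u+\pi I-DG$. By Lemma 3.1 and (2.3) with $H=DG$,
$$\operatorname{div}\mathcal E=\operatorname{div}\big([D,\mathcal P]G+E''-JDG\big).$$
We have $JDG=\partial_kJ(u_kG)\in\mathcal O(\nu A)$, and hence also $J\pi=\mathcal QJDG\in\mathcal O(\nu A)$. Therefore both the tensor on the right and $J\mathcal E$ belong to $\mathcal O(\nu A)$. Lemma 2.3 concludes the proof. ∎

### 3.2. Flow boxes

Fix $\eta,\epsilon\in(0,\frac1{10})$ and $c,M>0$. For large $\lambda$ and $\lambda^{-1}\le\delta\le\lambda^{-\eta-2\epsilon}$, put
$$\nu=\delta^{1/2}\lambda^{1+\eta/2},\qquad\kappa=\lambda^{-\epsilon},\qquad\mu=\nu/\kappa\le\lambda,\qquad\theta=\lambda^{-\eta/2-\epsilon}=\delta^{1/2}\lambda/\mu. \tag{3.1}$$

**Assumption 3.3.** *The field $u$ is smooth on $\mathbb M$ and $|u|\le M$. The tensor $R$ is symmetric and compactly supported, and*
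$$\nabla u\in\mathcal O^*_{u,\lambda,\nu}(\nu),\qquad R\in\mathcal O^*_{u,\lambda,\nu}(\delta).$$
*Within distance $\lambda^\epsilon/\nu$ of $\operatorname{supp}R$, we have $\operatorname{div}u=0$ and $|u|\ge c$.*

For the rest of this section $\mathcal O=\mathcal O_{u,\lambda,\mu}$. Then (2.2) holds.

Let $x_0$ lie within distance $C/\nu$ of $\operatorname{supp}R$. Choose Euclidean coordinates centred at $x_0$ with $e_3=u(x_0)/|u(x_0)|$. On the ball $|x|<10/\mu$, put $v=u_h/u_3$ and $\bar D=D/u_3$. Fix an integer $N\ge3/\epsilon$ and define
$$X^a=x^a+\sum_{k=1}^N\frac{(-x^3)^k}{k!}\bar D^{k-1}v^a\quad(a=1,2),\qquad X^3=x^3.$$

Since $v(0)=0$ and $\nabla v\in\mathcal O(\nu)$, we have $v\in\mathcal O(\kappa)$. Also $x^3\in\mathcal O(1/\mu)$. Lemma 2.1(a), applied in the class $\mathcal O_{u,\lambda,\nu}$, gives $\bar D^kv\in\mathcal O(\nu^k)$ and $\nabla\bar D^kv\in\mathcal O(\nu^{k+1})$ for $k\le N$. The sum defining $X^a$ telescopes under $\bar D$. Therefore
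$$\nabla X-I\in\mathcal O(\kappa),\qquad DX^a=u_3\frac{(-x^3)^N}{N!}\bar D^Nv^a\in\mathcal O(\lambda^{-3}). \tag{3.2}$$
In particular, $X$ is a coordinate system. We call $\mathcal B=\{\max_i|X^i|<5/\mu\}$ the *flow box* at $x_0$.

In these coordinates, $D=u_3\partial_{X^3}+(DX^a)\partial_{X^a}$. By (3.2), the fields $\lambda^{-1}\partial_{X^1},\lambda^{-1}\partial_{X^2},\mu^{-1}\partial_{X^3}$ and the fields defining $\mathcal O$ are combinations of each other with coefficients in $\mathcal O(1)$. By Lemma 2.1(c), the two families define the same class on $\mathcal B$.

Define
$$\mathcal If=\int_{-5/\mu}^{X^3}\frac f{u_3}\,dX^3,\qquad\langle f\rangle=\mu\,\mathcal If\big|_{X^3=5/\mu}.$$
For $f\in\mathcal O(A)$ we then have
$$\mathcal If\in\mathcal O(A/\mu),\qquad\langle f\rangle\in\mathcal O(A),\qquad D\mathcal If-f\in\mathcal O(\lambda^{-2}A). \tag{3.3}$$
If $f$ has compact support in $\mathcal B$ and $\langle f\rangle=0$, then $\mathcal If$ has compact support in $\mathcal B$.

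### 3.3. Moving the stress onto disjoint slices

**Proposition 3.4.** *Under Assumption 3.3 there are an antisymmetric $\Psi^\circ\in\mathcal O(\delta/\mu)$, a scalar $\pi\in\mathcal O(\delta)$, a vector field $\zeta\in\mathcal O(\delta^{1/2})$ and a symmetric $R^\circ\in\mathcal O(\delta\theta^2)$, all supported within distance $C/\nu$ of $\operatorname{supp}R$, with the following properties. The field $w^\circ=\operatorname{div}\Psi^\circ\in\mathcal O(\delta^{1/2}\theta)$ satisfies*
$$\operatorname{div}\big(R+u\otimes w^\circ+w^\circ\otimes u+\zeta^{\otimes2}+\pi I\big)=\operatorname{div}R^\circ. \tag{3.4}$$
*Moreover, near $\operatorname{supp}\zeta$ there is a function $\phi$ such that*
$$\nabla\phi\in\mathcal O(1),\qquad|\nabla\phi|\ge\tfrac12,\qquad(u+w^\circ)\cdot\nabla\phi,\ \ \zeta\cdot\nabla\phi\in\mathcal O(\delta^{1/2}\theta^2). \tag{3.5}$$

*Proof.* Fix an integer $m$ with $\kappa^m\le\theta^2$. It depends only on $\eta$ and $\epsilon$.

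*Step 1. The slices.* Take a maximal $\mu^{-1}$-separated set $\{x_\alpha\}$, and a partition of unity $\chi_\alpha\in\mathcal G_{1/\mu}(1)$ with $\chi_\alpha$ supported in $|x-x_\alpha|\le2/\mu$. Consider the flow boxes $\mathcal B_\alpha$ at the points $x_\alpha$ near $\operatorname{supp}R$. Each of them meets a bounded number of others.

In each box we choose $6m$ slices
$$\{x\in\mathcal B_\alpha:\ |\mu X_\alpha^3-s|\le s_0\},\qquad s\in[-1,1],$$
so that all slices of all boxes are mutually disjoint. Here $s_0>0$ is a small constant.

To see that this is possible, note that the vectors $e_3$ of two intersecting boxes differ by $\lesssim\kappa$. Hence $\mu X_\alpha^3-\mu X^3_{\alpha'}$ is constant up to $o(1)$ on their intersection. Choose the slices one at a time. Each of the at most $Cm$ slices already chosen nearby excludes an interval of values of $s$ of length at most $6s_0$. So there is always room if $6Cms_0<1$.

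*Step 2. One round.* Let $H\in\mathcal O(A)$ be symmetric, with $|H|\le A$. In every box on which $\chi_\alpha H\not\equiv0$, take six unused slices. Let $g_j=g_j(\mu X^3)$ be a cut-off supported inside the $j$-th of them, normalized by $\int g_j(t)^2dt=1$. Let $\psi=\psi(\mu X_h)$ equal one for $\mu|X_h|\le3$ and vanish for $\mu|X_h|\ge4$. Define
$$Y_j=(\nabla X)^{-1}\xi_j,\qquad\mathsf W_j=\langle u_3g_j^2Y_j^{\otimes2}\rangle=\xi_j^{\otimes2}+\mathcal O(\kappa).$$
Since $|\langle\chi_\alpha H\rangle|\le CA/c$, there is a constant $C_1=C_1(c)$ for which we may set
$$\zeta_{\alpha j}=(C_1Au_3)^{1/2}\,\psi\,g_j\,\Gamma_j\Big(\mathsf W,\,I-\frac{\langle\chi_\alpha H\rangle}{C_1A}\Big)Y_j\in\mathcal O(A^{1/2}).$$

By (2.4), the tensor
$$F_\alpha=C_1A\psi^2u_3g_1^2\,I-\chi_\alpha H-\sum_j\zeta_{\alpha j}^{\otimes2}$$
satisfies $\langle F_\alpha\rangle=0$. Hence $G=\sum_\alpha\mathcal I_\alpha F_\alpha$ is smooth and symmetric, and $G\in\mathcal O(A/\mu)$. By (3.3),
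$$H+\sum_{\alpha,j}\zeta_{\alpha j}^{\otimes2}+DG=\pi'I+\mathcal O(\lambda^{-2}A),\qquad\text{with }\pi'\in\mathcal O(A).$$

Lemma 3.2, applied to $G$, now gives $w=\operatorname{div}\Psi$ with $\Psi\in\mathcal O(A/\mu)$, a scalar $\pi''\in\mathcal O(A)$ and a symmetric $H'\in\mathcal O(\kappa A)$ such that
$$\operatorname{div}\Big(H+u\otimes w+w\otimes u+\sum_{\alpha,j}\zeta_{\alpha j}^{\otimes2}+\pi''I\Big)=\operatorname{div}H'.$$
The supports have grown by at most $C/\nu$.

*Step 3. Iteration.* Perform $m$ rounds, starting from $H=R$ and replacing $H$ by $H'$ each time. In the $i$-th round we can take $A=\ell\kappa^{i-1}\delta$. Add up the identities. Let $\zeta$ be the sum of all the fields $\zeta_{\alpha j}$. Their supports are disjoint, so $\zeta^{\otimes2}$ is the sum of their squares. This proves (3.4), with $R^\circ\in\mathcal O(\kappa^m\delta)$. The bound on $w^\circ$ follows from $\lambda\delta/\mu=\delta^{1/2}\theta$.

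*Step 4. The phase.* On a slice carrying $\zeta_{\alpha j}$, let $k_j$ be a horizontal unit vector orthogonal to $\xi_j$. Put
$$\phi_0=k_j\cdot X,\qquad\varphi=-\mathcal I(w^\circ\cdot\nabla\phi_0),\qquad\phi=\phi_0+\varphi.$$
We have $\zeta\cdot\nabla\phi_0=0$, and $\nabla\varphi\in\mathcal O(\lambda\delta^{1/2}\theta/\mu)=\mathcal O(\theta^2)$. By (3.2) and (3.3),
$$(u+w^\circ)\cdot\nabla\phi=D\phi_0+(D\varphi+w^\circ\cdot\nabla\phi_0)+w^\circ\cdot\nabla\varphi\in\mathcal O(\lambda^{-2}+\delta^{1/2}\theta^3).$$
Since $\lambda^{-2}\le\delta^{1/2}\theta^2$, this proves (3.5). ∎

## 4. The non-linear setting: one step of the iteration

Let $\Theta$ be a fixed periodic Gevrey function such that $\Theta$ has mean zero and $\Theta^2$ has mean one.

**Lemma 4.1.** *Let $1\le\mu\le\lambda\le\Lambda$, $\delta\le1$ and $\mathcal O=\mathcal O_{u,\lambda,\mu}$. Assume that $|u|\lesssim1$ and $\nabla u\in\mathcal O(\mu)$. Let $\zeta\in\mathcal O(\delta^{1/2})$ have compact support. Suppose that, near this support, $\operatorname{div}u=0$ and*
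$$\nabla\phi\in\mathcal O(1),\qquad|\nabla\phi|\ge\tfrac12,\qquad D\phi,\ \zeta\cdot\nabla\phi\in\mathcal O(\omega),$$
*where $\max(\mu,\delta^{1/2}\lambda)/\Lambda\le\omega\le\delta^{1/2}$. Put $\mathcal O'=\mathcal O_{u,\Lambda,\delta^{1/2}\Lambda}$.*

*Then there are an antisymmetric $\Psi\in\mathcal O'(\delta^{1/2}/\Lambda)$ and a symmetric $S\in\mathcal O'(\delta^{1/2}\omega)$, supported within distance $1/\mu$ of $\operatorname{supp}\zeta$, such that $w=\operatorname{div}\Psi$ satisfies*
$$w-\Theta(\Lambda\phi)\zeta\in\mathcal O'(\omega),\qquad\operatorname{div}\big((u+w)^{\otimes2}-u^{\otimes2}\big)=\operatorname{div}(\zeta^{\otimes2}+S).$$

*Proof.* Since $\mu\le\delta^{1/2}\Lambda\le\Lambda$, we have $\mathcal O\subset\mathcal O'$. Moreover, (2.2) holds with $(\nu,\mu,\lambda)$ replaced by $(\mu,\delta^{1/2}\Lambda,\Lambda)$. We use the operators of Section 2 with these parameters. By Lemma 2.1(b), every periodic Gevrey function of $\Lambda\phi$ belongs to $\mathcal O'(1)$.

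Let $\Theta_1$ and $\Theta_2$ be periodic primitives of $\Theta$ and $\Theta^2-1$. Put
$$\mathsf A=\frac{\zeta\otimes\nabla\phi-\nabla\phi\otimes\zeta}{|\nabla\phi|^2},\qquad\Psi=\frac{\Theta_1(\Lambda\phi)}\Lambda\mathsf A,\qquad\widetilde\Psi=\frac{\Theta_2(\Lambda\phi)}\Lambda\mathsf A.$$
We have $\mathsf A\nabla\phi=\zeta+\mathcal O(\omega)$ and $\Lambda^{-1}\operatorname{div}\mathsf A\in\mathcal O(\omega)$. Hence
$$w=\Theta(\Lambda\phi)\zeta+\mathcal O'(\omega),\qquad\operatorname{div}\widetilde\Psi=(\Theta(\Lambda\phi)^2-1)\zeta+\mathcal O'(\omega).$$
It follows that
$$w_iw_j-\zeta_i\zeta_j=\partial_k(\zeta_i\widetilde\Psi_{jk})+\mathcal O'(\delta^{1/2}\omega).$$
The first term on the right is divergence free. Its image under $J$ lies in $\mathcal O'(\mu\delta/\Lambda)\subset\mathcal O'(\delta^{1/2}\omega)$.

For the linear terms we use Lemma 3.1, together with
$$D\Psi=\Theta(\Lambda\phi)(D\phi)\mathsf A+\Lambda^{-1}\Theta_1(\Lambda\phi)D\mathsf A\in\mathcal O'(\delta^{1/2}\omega).$$
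Thus $E=(u+w)^{\otimes2}-u^{\otimes2}-\zeta^{\otimes2}$ satisfies the hypotheses of Lemma 2.3 with $A=\delta^{1/2}\omega$. ∎

**Proposition 4.2.** *Let (3.1) and Assumption 3.3 hold. Put $\Lambda=\lambda\theta^{-3}$ and $\mathcal O'=\mathcal O_{u,\Lambda,\delta^{1/2}\Lambda}$. There are*
$$w\in\mathcal O'(\delta^{1/2}),\qquad\pi\in\mathcal O'(\delta),\qquad R'\in\mathcal O'(\delta\theta^2),$$
*supported within distance $C/\nu$ of $\operatorname{supp}R$ and with $R'$ symmetric, such that*
$$\operatorname{div}\big((u+w)^{\otimes2}-u^{\otimes2}+\pi I+R\big)=\operatorname{div}R'.$$
*Moreover, $w=\operatorname{div}\Psi$ with $\Psi$ antisymmetric and $|\Psi|\lesssim\delta/\mu$.*

*Proof.* Apply Proposition 3.4 and put $\tilde u=u+w^\circ$. We have $\delta^{1/2}\theta=\theta^2\mu/\lambda$. Hence $\mathcal O_{\tilde u,\lambda,\mu}=\mathcal O_{u,\lambda,\mu}$ by (R3), and $\nabla\tilde u$ belongs to this class with size $\mu$.

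Lemma 4.1 applies to $\tilde u,\zeta,\phi$ with $\omega=\delta^{1/2}\theta^2=\mu/\Lambda$. Let $\tilde w$ and $S$ be the wave and the stress that it provides. By (R3), their class coincides with $\mathcal O'$. Put
$$w=w^\circ+\tilde w,\qquad R'=R^\circ+(w^\circ)^{\otimes2}+S.$$
The identity follows from (3.4), and each term of $R'$ belongs to $\mathcal O'(\delta\theta^2)$. The bound on $\Psi$ holds because $\delta^{1/2}/\Lambda\le\delta/\mu$. ∎

## 5. The iteration and proof of Theorem 1.1

### 5.1. Removing a stress that vanishes on the boundary

**Theorem 5.1.** *Let $U\subset\mathbb M$ be a bounded open set and let $0<3\beta<\gamma<1$. Let $u^0\in C^\gamma(\overline U)$ be divergence free, and let $R^0\in C^\gamma(\overline U)$ be symmetric and vanish on $\partial U$. Let $e$ be a continuous vector field on $\overline U$ with $|e|\le1$ and $u^0\cdot e\ge c>0$.*

*Then there are $W,\Pi\in C^\beta(\mathbb M)$, vanishing outside $U$, such that $u=u^0+W$ satisfies*
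$$\operatorname{div}W=0,\qquad\operatorname{div}\big(u^{\otimes2}-(u^0)^{\otimes2}+\Pi I+R^0\big)=0\quad\text{in }\mathbb M, \tag{5.1}$$
*where the tensor is extended by zero. Moreover, $u\cdot e\ge c/4$ and $|u|\le M$ on $\overline U$, where $M$ depends only on $c$, $\|u^0\|_\infty$ and $\|R^0\|_\infty$.*

*Proof.* Extend $R^0$ by zero. Extend $u^0$ to a $C^\gamma$ field on $\mathbb M$ with comparable norms. Let $d(x)=\operatorname{dist}(x,\mathbb M\setminus U)$.

*Step 1. States.* For small $s>0$ put
$$\bar u_s=\rho_s*u^0,\qquad\chi_s=\rho_s*1_{\{d>9s\}},\qquad T_s=\chi_s\,(\rho_s*R^0).$$
Then $\bar u_s,T_s\in\mathcal G_s(1)$, and $\operatorname{div}\bar u_s=0$ on $\{d>s\}$. Since $|R^0|\le Cd^\gamma$, for $s'\le s$ we have
$$\bar u_{s'}-\bar u_s,\quad T_{s'}-T_s\ \in\ \mathcal G_{s'}(s^\gamma). \tag{5.2}$$

A *state at scale $s$* is a smooth triple $(W,\Pi,R)$, supported in $\{d\ge3s\}$ and with $R$ symmetric, such that $u=\bar u_s+W$ satisfies
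$$\operatorname{div}W=0,\qquad\operatorname{div}\big(u^{\otimes2}-\bar u_s^{\otimes2}+\Pi I+T_s\big)=\operatorname{div}R. \tag{5.3}$$
For example, $(0,0,T_s)$ is a state.

Suppose that (5.3) holds with supports in $\{d\ge2s\}$, and let $s'\le s/2$. We obtain a state at scale $s'$ by keeping $W$ and $\Pi$ and replacing $R$ with
$$R+W\otimes(\bar u_{s'}-\bar u_s)+(\bar u_{s'}-\bar u_s)\otimes W+T_{s'}-T_s. \tag{5.4}$$

*Step 2. Making the stress small.* In this step the large parameter is $1/s$. We claim that, for small $s$, there is a state at scale $s$ with
$$u\in\mathcal G_{s^{C_2}}(1),\qquad R\in\mathcal G_{s^{C_2}}(s),\qquad u\cdot e\ge c/2\ \text{ on }\overline U,\qquad|u|\le M-1. \tag{5.5}$$
Here $C_2$ is an absolute constant and $M$ is as in the statement.

Let $A=C_1(1+\|R^0\|_\infty)$, with $C_1$ a large absolute constant. Since $\chi_{s/2}=1$ on $\operatorname{supp}T_s$, formula (2.4) gives
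$$A\chi_{s/2}^2I-T_s=\sum_{j=1}^6a_j^2\xi_j^{\otimes2},\qquad a_j\in\mathcal G_s(1),\qquad 0\le a_j\le CA^{1/2}.$$
Choose the profile $\Theta$ so that $\Theta\ge-\varepsilon_1$, where $\varepsilon_1=\varepsilon_1(c,A)$ is small. Such a profile is obtained from a tall narrow bump by subtracting its mean. Starting from $u=\bar u_s$, we add the six terms one after another.

Consider the $j$-th term, and suppose that the current field $u^{\rm old}$ belongs to $\mathcal G_h(1)$, with $h\le s$. Take a partition $\sum\psi_\alpha^2=1$, with $\psi_\alpha\in\mathcal G_{hs}(1)$ supported in balls of radius $2hs$ centred at points $x_\alpha$. Split the balls into an absolutely bounded number of families, each consisting of disjoint balls.

For each ball, choose a unit vector $k_\alpha$ orthogonal to both $\xi_j$ and $u^{\rm old}(x_\alpha)$. Choose also a sign $\sigma_\alpha$ with $\sigma_\alpha\,\xi_j\cdot e(x_\alpha)\ge0$. For each family in turn, apply Lemma 4.1 to the current field $u$, with
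$$\zeta=\sum_\alpha\sigma_\alpha a_j\psi_\alpha\,\xi_j,\qquad\phi=k_\alpha\cdot x\ \text{ on the ball }\alpha,\qquad\delta=1,\qquad\omega=s.$$
If $h'\le hs$ is the current isotropic scale, we take $\lambda=\mu=1/h'$ and $\Lambda=1/(h's)$. By (R2), the classes in the lemma are then $\mathcal G_{h'}$ and $\mathcal G_{h's}$.

We check the hypothesis on $D\phi$. On the ball $\alpha$,
$$u\cdot\nabla\phi=\big(u^{\rm old}-u^{\rm old}(x_\alpha)\big)\cdot k_\alpha+\sum w\cdot k_\alpha,$$
where the sum runs over the waves already added for this value of $j$. The first term belongs to $\mathcal G_{hs}(s)$. Each of these waves is parallel to $\xi_j$ up to an error in $\mathcal G_{h'}(s)$. So the hypothesis holds, and each application divides the scale by $1/s$.

After an absolutely bounded number of applications, (5.3) holds with $\Pi=-A\chi_{s/2}^2$ and with $R$ equal to the sum of the errors $S$. The supports lie in $\{d\ge3s\}$. As $s\to0$, each wave satisfies
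$$|w|\le C\|\Theta\|_\infty A^{1/2}+o(1),\qquad w\cdot e\ge-C\varepsilon_1A^{1/2}-o(1),$$
where we used the choice of signs and the continuity of $e$. This proves (5.5).

*Step 3. The parameters.* Choose $\beta'$ with $\max(\beta,\gamma/4)<\beta'<\gamma/3$. Then $\gamma(1-\beta')>2\beta'$. Put
$$a=\frac\gamma{2C_2+4},\qquad\epsilon=\frac{1-3\beta'}{8\beta'}\,\eta,\qquad\text{so that}\quad\frac{3\eta}2+4\epsilon=\frac\eta{2\beta'}.$$
Fix $\eta>0$ so small that $\eta,\epsilon<\frac1{10}$ and
$$\eta+2\epsilon\le a,\qquad\gamma(1-\beta'-\epsilon)\ge2\beta'+\eta+2\epsilon,\qquad\beta\Big(1+\frac\eta{2\beta'}\Big)<\beta'. \tag{5.6}$$
With $s$ as in Step 2, define
$$\lambda_0=s^{-C_2-2},\qquad\delta_0=s^{\gamma/2}=\lambda_0^{-a},\qquad\lambda_{q+1}=\lambda_q^{1+\eta/(2\beta')},\qquad\delta_{q+1}=\delta_q\lambda_q^{-\eta}.$$
The product $\delta_q\lambda_q^{2\beta'}$ does not depend on $q$, so $\lambda_q^{-2\beta'}\le\delta_q\le\lambda_q^{-a}$.

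Define $\nu_q,\mu_q,\theta_q$ by (3.1), and put $\Lambda_q=\lambda_q\theta_q^{-3}$ and $s_q=\lambda_q^\epsilon/\nu_q$. If $s$ is small, then $s_{q+1}\le s_q/2$ and
$$\Lambda_q=\lambda_q^{-\epsilon}\lambda_{q+1},\qquad\max\big(\delta_q^{1/2}\Lambda_q,\ s_{q+1}^{-1}\big)\le\lambda_q^{-\epsilon}\nu_{q+1}\le\Lambda_q, \tag{5.7}$$
$$s_q^\gamma\le\delta_q\theta_q^2=\lambda_q^{-2\epsilon}\delta_{q+1}. \tag{5.8}$$
The inequality in (5.8) follows from $s_q\le\lambda_q^{-(1-\beta'-\epsilon)}$ and (5.6).

*Step 4. The induction.* We construct states $(W_q,\Pi_q,R_q)$ at the scales $s_q$ such that $u_q=\bar u_{s_q}+W_q$ satisfies $|u_q|\le M$, $u_q\cdot e\ge c/4$ on $\overline U$, and
$$\nabla u_q\in\mathcal O^*_{u_q,\lambda_q,\nu_q}(\nu_q),\qquad R_q\in\mathcal O^*_{u_q,\lambda_q,\nu_q}(\delta_q). \tag{5.9}$$

For $q=0$, note that $s_0\le s^{C_2}$. Apply (5.4) to the state of Step 2, with $s'=s_0$. This gives $u_0\in\mathcal G_{s_0}(1)$ and $R_0\in\mathcal G_{s_0}(s^\gamma)$. Now use (R2) and $1/s_0=\lambda_0^{-\epsilon}\nu_0$. The factors $\lambda_0^{-\epsilon}$ and $s^\gamma/\delta_0$ absorb the powers of $\ell$, so (5.9) holds.

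Given the $q$-th state, Assumption 3.3 holds with $c/4$ in place of $c$. Proposition 4.2 provides $w_q,\pi_q,R_q'$. The triple $(W_q+w_q,\Pi_q+\pi_q,R_q')$ satisfies (5.3) and is supported in $\{d\ge2s_q\}$. We pass to the scale $s_{q+1}$ by (5.4).

To estimate the new state, consider the class
$$\mathcal O''=\mathcal O_{u_q,\ \lambda_q^{-\epsilon}\lambda_{q+1},\ \lambda_q^{-\epsilon}\nu_{q+1}}.$$
By (5.7) and (R2), it contains both the class $\mathcal O'$ of Proposition 4.2 and $\mathcal G_{s_{q+1}}$. By (R1), $W_{q+1}=u_q+w_q-\bar u_{s_q}\in\mathcal O''(1)$. Then (5.2) and (5.8) give
$$u_{q+1}-u_q\in\mathcal O''(\delta_q^{1/2}),\qquad\nabla u_{q+1}\in\mathcal O''(\lambda_q^{-\epsilon}\nu_{q+1}),\qquad R_{q+1}\in\mathcal O''(\lambda_q^{-2\epsilon}\delta_{q+1}).$$
By (R3), we may replace $u_q$ with $u_{q+1}$ in the definition of $\mathcal O''$.

The exponent in $\ell=(\log\lambda_q)^C$ does not depend on $q$, because (5.9) contains no constants. Hence $\ell\le\lambda_q^\epsilon$ for all $q$ if $s$ is small, and (5.9) follows for $q+1$. The two pointwise bounds persist because $\sum_q\|u_{q+1}-u_q\|_\infty\to0$ as $s\to0$.

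*Step 5. The limit.* By interpolation,
$$\|w_q\|_{C^\beta}+\|\pi_q\|_{C^\beta}\lesssim\delta_q^{1/2}\lambda_{q+1}^\beta=\delta_0^{1/2}\lambda_0^{\beta'}\,\lambda_q^{\beta(1+\eta/(2\beta'))-\beta'}. \tag{5.10}$$
This is summable by (5.6). So $W_q$ and $\Pi_q$ converge in $C^\beta(\mathbb M)$. Also $\bar u_{s_q}\to u^0$, $T_{s_q}\to R^0$ and $R_q\to0$ uniformly. Passing to the limit in (5.3) gives (5.1). ∎

### 5.2. Proof of Theorem 1.1

The necessity of (1.4) follows by testing (1.2) with the constant $1$ and with $K$, whose gradient is antisymmetric.

For sufficiency, fix $r>3$ such that $\gamma=1-3/r>3\beta$. A Lipschitz extension of $B_*$, corrected by Bogovskii's theorem, gives a divergence free field $u^1\in W^{1,r}(\Omega)\subset C^\gamma(\overline\Omega)$ with trace $B_*$.

*Step 1. The zeros.* Let $\Omega\subset\mathbb R^3$. We modify $u^1$ in a compact subset of $\Omega$ so that it has finitely many zeros, near each of which it is a linear gradient field.

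The zero set of $u^1$ is compact in $\Omega$. Let $\chi\in C_c^\infty(\Omega)$ equal one in a neighbourhood of it. Using the Newtonian potential of $1_\Omega u^1$, write $u^1=\operatorname{curl}\mathsf A+\nabla h$ in $\Omega$, with $\mathsf A\in W^{2,r}_{\rm loc}$ and $h$ harmonic. Consider
$$u^1+\operatorname{curl}\big[\chi\,(\rho_s*\mathsf A-\mathsf A+\tfrac12a\times x)\big].$$
For small $s$ and small $a\in\mathbb R^3$, this field is uniformly close to $u^1$ and smooth near its zeros. By Sard's theorem, the zeros are nondegenerate for almost every such $a$.

Near a zero, which we place at the origin, the field has a vector potential $\frac13(\mathsf Mx)\times x+O(|x|^3)$, with $\mathsf M$ invertible and traceless. Cutting off the remainder in a sufficiently small ball creates no new zeros.

Next, $\mathsf M$ can be joined to a diagonal matrix by a smooth path $\mathsf M_t$ of invertible traceless matrices. Indeed, conjugate it to real Jordan form within the connected group $GL^+(3)$, and then shrink the off-diagonal entries to zero. In the case of nonreal eigenvalues, the trace condition forces their real part to be nonzero, so invertibility is kept.

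In the ball where the field is linear, replace the potential by $\frac13(\mathsf M_{t(|x|)}x)\times x$, where $t$ runs through the path and varies slowly with $\log|x|$. Its curl is $\mathsf M_{t}x+O(|x|^2|t'|)$, which vanishes only at the origin. Call the resulting field $u^0$.

*Step 2. The stress.* Let $P^0$ be a Lipschitz extension of $P_*$ that equals $\frac12|u^0|^2$ near the zeros. The field
$$F=\operatorname{div}\big((u^0)^{\otimes2}-P^0I\big)\in L^r(\Omega)$$
vanishes near the zeros. By (1.4), it is orthogonal to the Killing fields.

Let $U$ be $\Omega$ with small closed balls around the zeros removed. Lemma 2.4 gives a symmetric $R^0\in W_0^{1,r}(U)$ with $\operatorname{div}R^0=F$. After extension by zero, this identity holds in $\Omega$.

Apply Theorem 5.1 with $e=u^0/|u^0|$. Then $B=u^0+W$ and $P=P^0-\Pi$ solve (1.2) in $\Omega$ and have the required traces. The field $B$ has the same zeros as $u^0$.

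*Step 3. The slab.* Let $\bar f>0$ be the common mean of $B_{*3}$ on the two plates, and put
$$V=\nabla_h\Delta_h^{-1}\big(B_{*3}|_{x_3=0}-\bar f\big)-\int_0^{x_3}u_h^1\,dx_3\in W^{1,r}.$$
Then $\operatorname{div}_hV=u_3^1-\bar f$. Let $\chi(x_3)\in[0,1]$ equal one near both plates and be supported where $u_3^1>0$. The field
$$u^0=\chi u^1+(1-\chi)\bar fe_3-\chi'V$$
is divergence free, has trace $B_*$, and satisfies $u_3^0>0$. We conclude as in Step 2, with $U=\Omega$ and $e=e_3$. ∎

### 5.3. Proof of Corollary 1.2

Let $\Gamma$ be the given smooth piece of the boundary. We may add to $B_*$ a smooth tangent field $\tau$ compactly supported in $\Gamma$, and we may choose $P_*$ freely. This does not change the data (1.3) and creates no zeros.

To satisfy (1.4), it suffices to show that the functionals
$$K\mapsto\int_{\partial\Omega}\big[(B_*\cdot n)\tau-P_*n\big]\cdot K$$
fill the dual of the space of Killing fields. A Killing field annihilated by all of them satisfies $K\cdot n=0$ on $\partial\Omega$ and $K_\tau=0$ on $\Gamma$. It therefore vanishes on $\Gamma$, and hence identically. ∎

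**Remark 5.2.** In the slab, (1.4) says that $B_{*3}$, $B_{*3}B_{*h}$ and $B_{*3}^2-|B_{*h}|^2-2p_*$ have the same integrals over the two plates. Fix a smooth positive $B_{*3}$ with equal fluxes.

Suppose that $p$ is given on $\partial\Omega_-$, and that $j\cdot n$ is given on one plate, as a smooth function of mean zero. Here $j\cdot n$ is understood as the surface curl of $B_h$. We meet the conditions by choosing $B_{*h}$ constant on the other plate and $p_*$ constant on $\partial\Omega_+$.

If $p$ is given on both plates, take $B_{*h}=0$ on a suitable one of them. On the other, take a suitable multiple of a nonzero field $\tau$ with $\int B_{*3}\tau=0$. Thus all the Grad–Rubin problems have $C^\beta$ solutions with $B_3>0$ for arbitrarily large smooth data.

### 5.4. Proof of Theorem 1.3(iii)

Let $U\Subset\Omega$ be a ball on whose closure $\bar B\ne0$, and let $b\in C_c^\infty(U)$ be divergence free and nonzero. Fix the parameters of Step 3 of the proof of Theorem 5.1, but take $\lambda_0$ large and $\delta_0=\lambda_0^{-2\beta'}$. Put
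$$t=\delta_0\lambda_0^{-\epsilon},\qquad u^0=\bar B+tb,\qquad R^0=(u^0)^{\otimes2}-\bar B^{\otimes2}.$$
The state $(0,0,T_{s_0})$ already satisfies (5.9), so Step 2 is not needed. By (5.1), the iteration yields a weak solution $B=\bar B+tb+W$, $P=\bar P-\Pi$. By (5.10), it tends to $(\bar B,\bar P)$ in $C^\beta$ as $\lambda_0\to\infty$.

The bound on $\Psi$ in Proposition 4.2 gives $|\int W\cdot b|\lesssim\delta_0/\mu_0$. This is much smaller than $t$, because $\mu_0\ge\lambda_0^{1/2}$. Hence $\int(B-\bar B)\cdot b\ne0$. ∎

## 6. Rigidity above the exponent 1/3

Let $(B,p)\in C^\beta$ be a weak solution with $\beta>1/3$, and let $(\bar B,\bar p)$ be a $C^1$ solution. Put $v=B-\bar B$ and $q=\bar P-P$. Then
$$\operatorname{div}(v\otimes B)+\nabla q=-v\cdot\nabla\bar B.$$
Mollify this equation at scale $s$ in the interior and multiply it by $v_s$. As in [8, 10], we have $(v\otimes B)_s-v_s\otimes B_s=O(s^{2\beta})$ and $\nabla v_s=O(s^{\beta-1})$. Letting $s\to0$, we obtain
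$$\operatorname{div}\big(\tfrac12|v|^2B+qv\big)=-v\cdot(v\cdot\nabla\bar B). \tag{6.1}$$

**Proof of Theorem 1.3(i).** For $\bar B=0$ and $\bar P=0$, identity (6.1) reads $\operatorname{div}(pB)=0$. Hence $\int_{\partial\Omega}p_*B_*\cdot n=0$.

In the slab, let $g\not\equiv0$ be a smooth horizontal field of mean zero. Take $(B_*,p_*)=(e_3+g,-\frac12|g|^2)$ on the lower plate and $(B_*,p_*)=(e_3,0)$ on the upper one. These data satisfy (1.4), but $\int_{\partial\Omega}p_*B_*\cdot n\neq0$. ∎

**Proof of Theorem 1.3(ii).** We have $v=0$ on $\{x_3=0\}$ and $v_3=0$ on $\{x_3=L\}$. We may assume that $B_3\ge\frac12$. Let $\|\cdot\|$ and $\|\cdot\|_+$ be the $L^2$ norms on $\Omega$ and on $\{x_3=L\}$. Test (6.1) with $A+L-x_3$, where $A>0$. This gives
$$\tfrac14\|v\|^2+\tfrac A4\|v\|_+^2\le\Big|\int_\Omega qv_3\Big|+C(1+A)\varepsilon_0\|v\|^2. \tag{6.2}$$

It remains to estimate the pressure work. Since $\int_\Omega v_3=0$, we can solve $\Delta\Phi=v_3$ with $\partial_3\Phi=0$ on both plates. The solution belongs to $C^{2}(\overline\Omega)$, and $\|\nabla^2\Phi\|+\|\nabla\Phi\|_+\le C\|v\|$.

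The tensor
$$E=B^{\otimes2}-\bar B^{\otimes2}+qI=v\otimes e_3+e_3\otimes v+qI+E',\qquad|E'|\le C\varepsilon_0|v|,$$
is divergence free. The horizontal part of $Ee_3$ vanishes on the lower plate and equals $B_3v_h$ on the upper one. Testing with $\nabla\Phi$, we find
$$2\int_\Omega v\cdot\nabla\partial_3\Phi+\int_\Omega qv_3+\int_\Omega E':\nabla^2\Phi=\int_{\{x_3=L\}}B_3\,v_h\cdot\nabla_h\Phi.$$
The first integral vanishes, because $v$ is divergence free and tangent to the boundary. Hence
$$\Big|\int_\Omega qv_3\Big|\le C\varepsilon_0\|v\|^2+C\|v\|_+\|v\|\le\big(C\varepsilon_0+\tfrac18\big)\|v\|^2+2C^2\|v\|_+^2.$$
Take $A=8C^2$ in (6.2), and then take $\varepsilon_0$ small. It follows that $v=0$. ∎

## 7. Breakdown of classical solutions: proof of Theorem 1.4

**Part (i).** The field $u^0=V_0(y)\mathsf t$ is divergence free, and
$$u^0\cdot\nabla u^0=\frac{V_0^2\,\mathsf k}{1-\mathsf ky_1}\,\mathsf n$$
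is bounded uniformly in $\sigma$.

A Killing field tangent to all faces of the duct vanishes at its vertices, and is therefore zero. So we can choose $P^0$ in a fixed finite dimensional space of smooth functions, uniformly bounded, such that $F=u^0\cdot\nabla u^0-\nabla P^0$ is orthogonal to the Killing fields.

Lemma 2.4, with $1-3/r>3\beta$, gives a stress $R^0$ with $\operatorname{div}R^0=F$ and with $\|R^0\|_\infty$ bounded independently of $\sigma$. Theorem 5.1, with $e=\mathsf t$ and $c=\frac12$, proves (i).

**Part (ii).** Write $B=V\mathsf t+v_1\mathsf n+v_2\mathsf b$. On the edge we have $v=0$, since $B$ is tangent to both walls. From now on all quantities are evaluated on the edge, and primes denote $d/ds$. We work on the maximal interval starting at $s=0$ on which $V>0$.

*The velocity gradient.* By tangency, $\tau_\pm$ are eigenvectors of $\nabla_yv$. Call the eigenvalues $a_\pm$. The condition $\operatorname{div}B=0$ gives $a_++a_-=-V'$. Define $Y$ by $Y(0)=0$ and $2VY'=a_+-a_-$. Then
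$$a_\pm=-\tfrac12V'\pm VY',\qquad j_{\mathsf t}=\partial_1v_2-\partial_2v_1=-2VY'\cot\vartheta. \tag{7.1}$$
Since $v=0$ on the inlet, $Y'(0)=0$.

*The pressure gradient.* The transverse components of the current are $j_1=\partial_2V$ and $j_2=\mathsf kV-\partial_1V$. From $\nabla p=j\times B$ we get
$$\partial_1p=\mathsf kV^2-V\partial_1V,\qquad\partial_2p=-V\partial_2V.$$
In particular, $\nabla_yp=(0,\sigma)$ at $s=0$.

Put $p_\pm=\tau_\pm\cdot\nabla_yp$. Differentiating $B\cdot\nabla p=0$ along $\tau_\pm$ gives $Vp_\pm'+a_\pm p_\pm=0$. By (7.1),
$$p_\pm=\pm\sigma\sin\tfrac\vartheta2\;V^{1/2}e^{\mp Y},\qquad\text{and therefore}\qquad\partial_2p=\sigma V^{1/2}\cosh Y. \tag{7.2}$$
On the other hand, $|\partial_2p|\le V\sup|j|$, with the supremum taken along the edge. So $V$ is bounded below by a positive constant, and our interval is all of $[0,L]$.

*The current.* The $\mathsf t$-component of $B\cdot\nabla j=j\cdot\nabla B$ reads
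$$Vj_{\mathsf t}'-V'j_{\mathsf t}=\mathsf kVj_1+j_1\partial_1V+j_2\partial_2V=2\mathsf kV\partial_2V=-2\mathsf k\,\partial_2p.$$
Together with (7.1) and (7.2), this yields
$$Y''=\sigma\,\mathsf k\,\tan\vartheta\;V^{-3/2}\cosh Y,\qquad Y(0)=Y'(0)=0. \tag{7.3}$$

*Blow-up.* By (7.3), $Y\ge0$ and $Y'\ge0$. Let $\mathsf k\ge\mathsf k_0>0$ on $[s_1,s_1+l]$, and put
$$m=\sigma\,\mathsf k_0\tan\vartheta\,(\sup|B|)^{-3/2}.$$
On this interval $Y''\ge\frac m2e^Y$, so $(Y')^2\ge m(e^Y-e^{Y(s_1)})$. Since $Y$ stays finite,
$$l\le m^{-1/2}\int_0^\infty\frac{dt}{\sqrt{e^t-1}}=\frac\pi{\sqrt m}.$$
Therefore $\sup|B|\ge(\sigma\,\mathsf k_0\,l^2\tan\vartheta/\pi^2)^{2/3}$. ∎
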